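\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
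\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\HdR}{\mathrm{H}^1_{\mathrm{dR}}}
\newcommand{\Hrig}{\mathrm{H}^1_{\mathrm{rig}}}
\newcommand{\rH}{\mathrm{H}}
\let\ol\overline
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\title{Picard--Fuchs equations from Frobenius structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A second order Picard--Fuchs equation has a Frobenius structure at almost every prime, and its Frobenius traces are algebraic numbers of bounded degree. We show that these properties characterize Picard--Fuchs equations among irreducible Fuchsian equations with a logarithmic singularity. It suffices to know them for infinitely many primes and a positive proportion of points. For equations of uniformizing type, such as those attached to Ap\'ery-like recurrences, one prime with rational traces is enough.
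\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a number field $K$, let $D \subset C$ be a reduced divisor of degree $n \ge 1$, and put $U=C \setminus D$. Let $V$ be a rank two vector bundle with connection on $U$ whose determinant is trivial. The Bombieri--Dwork conjecture (see \cite{andre}) predicts that one can tell whether $V$ comes from geometry by studying it $p$-adically. We give a criterion of this kind.

Fix a model $(\cC,\cD)$ over $S=\Spec \cO_K[1/N]$, with $\cC$ smooth and proper and $\cD$ \'etale, and put $\cU=\cC \setminus \cD$. Let $\iota \colon K \to \ol{\bQ}_p$ be an embedding with $p \nmid N$. A {\bf Frobenius structure} on $V$ at $\iota$ is an overconvergent $F$-isocrystal $\cE$ on $\cU_k$, with coefficients in $\ol{\bQ}_p$, whose underlying connection is $V$. Here $k$ can be any finite extension of the residue field at $\iota$. We always scale Frobenius so that $\det \cE \cong \ol{\bQ}_p(-1)$. Each closed point $x$ of $\cU_k$ then has a Frobenius trace $a_x \in \ol{\bQ}_p$, and these numbers generate the {\bf trace field} of $\cE$.

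\begin{theorem} \label{mainthm}
Suppose that $V$ is irreducible over $\ol{K}$, has regular singularities with rational exponents, and has infinite local monodromy at some point of $D$. Then the following are equivalent:
\begin{enumerate}
\item There is an abelian scheme $A$ over $U_{\ol{K}}$ such that $V_{\ol{K}}$ is a direct summand of the Gauss--Manin connection $\HdR(A)$.
\item There is an integer $d$ such that, for all but finitely many $p$ and every $\iota$, the connection $V$ has a Frobenius structure at $\iota$ whose trace field has degree at most $d$.
\item There are an integer $d$, a real number $\delta>0$, and infinitely many primes $p$ with the following property. At some $\iota$, the connection $V$ has a Frobenius structure for which $a_x$ is algebraic of degree at most $d$ for at least $\delta \cdot \#\cU(k)$ of the points $x \in \cU(k)$.
\end{enumerate}
\end{theorem}

The content is the implication (c)$\Rightarrow$(a). Nothing is assumed about the density of the primes in (c), about the fields $k$, or about any relation between the Frobenius structures at different primes.

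We say that $V$ is {\bf of uniformizing type} if $2g-2+n>0$ and $V$ extends to a logarithmic connection on $C$ with nilpotent residues having a line subbundle $\cL$ for which the connection induces an isomorphism $\cL \to (V/\cL) \otimes \Omega^1_C(\log D)$. These connections come from second order equations with unipotent local monodromy and no apparent singularities.

\begin{theorem} \label{oneprime}
Suppose that $V$ is of uniformizing type, and has a Frobenius structure with trace field $\bQ$ at one embedding $\iota \colon K \to \ol{\bQ}_p$, where $p \nmid 2N$ is unramified in $K$. Then $V_{\ol{K}} \cong \HdR(A)$ for a family of elliptic curves $A$ over $U_{\ol{K}}$. This family has multiplicative reduction along $D$, and its classifying map $U_{\ol{K}} \to \cM_{1,1}$ is finite \'etale.
\end{theorem}

For example, Zagier \cite{zagier} studied the recurrences
\begin{displaymath}
(m+1)^2 u_{m+1}=(am^2+am+\lambda) u_m - bm^2 u_{m-1}, \qquad b(a^2-4b) \ne 0,
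\end{displaymath}
with $a,b,\lambda \in \bZ$. He conjectured that those with an integral solution have a modular origin. The corresponding differential equation
\begin{equation} \label{eq:apery}
\big( t(1-at+bt^2) y' \big)' + (bt-\lambda) y=0
\end{equation}
is of uniformizing type. Theorem~\ref{oneprime} and the classification in \cite{beauville} give the following.

\begin{corollary}
Suppose that \eqref{eq:apery} has a Frobenius structure with trace field $\bQ$ at one prime not dividing $2b(a^2-4b)$. Then, up to a fractional linear change of variable, it is the Picard--Fuchs equation of one of Beauville's six elliptic surfaces.
\end{corollary}

\begin{remark}
These results fall short of the Bombieri--Dwork conjecture in rank two, and of Zagier's conjecture. Those conjectures assume only global nilpotence or integrality, while we assume a Frobenius structure together with a bound on its traces. Theorem~\ref{mainthm} shows that, in the presence of a logarithmic singularity, this is exactly what remains to be proved.
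\end{remark}

\begin{remark}
The closest earlier results start from an $\ell$-adic sheaf on $\cU$. Snowden and Tsimerman \cite{st} treated rank two sheaves with rational traces, Krishnamoorthy, Yang, and Zuo \cite{kyz} allowed traces in a fixed number field, and Krishnamoorthy and Lam \cite{kl} treated rank three sheaves with totally real traces. In that setting a global Galois representation ties the primes together. We have no such representation, and so the trace field may vary with $p$ and may be ramified at $p$. For connections, the rigid case is understood by work of Katz \cite{katz}; see also \cite{eg}. Krishnamoorthy and Sheng \cite{ks} formulated a related conjecture, and proved it for rank one and rigid connections. Our connections may have any number of accessory parameters.
\end{remark}

\begin{question}
Suppose that $V$ has a Frobenius structure at almost every prime. Must the degrees of the trace fields be bounded?
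\end{question}

\subsection{Summary of the proof}

The implication (c)$\Rightarrow$(a) is proved in the following steps:
\begin{itemize}
\item Abe's companions and a theorem of Drinfeld realize each Frobenius structure in an abelian scheme $A_p$ of $\GL_2$-type over $\cU_k$.
\item Deligne's equidistribution theorem turns hypothesis (c) into a bound on the degree of the whole trace field, and thus on $\dim A_p$.
\item We use the Tate uniformization at a singular point to choose $A_p$ in its isogeny class so that its Hodge bundle has degree bounded independently of $p$.
\item As in \cite{st} and \cite{kyz}, the $A_p$ are now points of a mapping space of finite type. For large $p$ they therefore lift to characteristic zero.
\item The Gauss--Manin connection of the lift contains $V$ over a $p$-adic analytic subset of $C$. Christol's transfer theorem extends this across the singular discs, and so the containment is algebraic.
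\end{itemize}
For Theorem~\ref{oneprime}, we replace the mapping space with a rigidity argument due to Mochizuki.

\subsection{Outline}

Section~\ref{s:bg} collects the results we need on isocrystals and companions. In \S \ref{s:charp} we construct the abelian schemes in characteristic $p$ and bound their dimension. In \S \ref{s:lift} we lift them. Theorems~\ref{mainthm} and~\ref{oneprime} are proved in \S \ref{s:proof} and \S \ref{s:one}.

\section{Background} \label{s:bg}

In this section we fix $\iota$, and a finite field $k$ with $q$ elements as above. Every object over $\ol{\bQ}_p$ or $\ol{\bZ}_p$ is understood to be defined over a finite extension of $\bQ_p$ or $\bZ_p$.

\subsection{Unipotent connections}

A {\bf unipotent connection} is a vector bundle on $C_{\ol{\bQ}_p}$ with a connection having logarithmic poles along $D$ and nilpotent residues. Restriction to $U$ identifies these with the regular singular connections having unipotent local monodromy. For a connection $W$ on $U_{\ol{\bQ}_p}$, we write $W^{\dag}$ for its restriction to strict neighborhoods of the tube of $\cU_k$. We call $W$ {\bf overconvergent} if $W^{\dag}$ is an overconvergent isocrystal. The following lemma is standard; compare \cite[\S 6.4]{kedlaya1}.

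\begin{lemma} \label{transfer}
Let $W$ and $W'$ be overconvergent unipotent connections. Then $\Hom(W,W')=\Hom(W^{\dag},W'^{\dag})$, and every subquotient of $W^{\dag}$ comes from a subquotient of $W$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate on the residue disc of a point of $D$, vanishing at that point. By Christol's transfer theorem \cite{christol} (see also \cite[\S 3.6]{kedlaya1}), an overconvergent unipotent connection has the form $d+\nu\, dt/t$ on the whole disc $|t|<1$, for a constant nilpotent matrix $\nu$.

Consider such a connection on an annulus $r<|t|<1$. A section $\sum s_j t^j$ is horizontal if and only if $(j+\nu)s_j=0$ for all $j$, and so horizontal sections are constant. The connection is an iterated extension of trivial connections of rank one, which are simple. Every non-zero subobject therefore contains a non-zero horizontal section. Dividing by this section and using induction, we see that every subobject on the annulus is given by a constant $\nu$-stable subspace.

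Thus morphisms $W^{\dag} \to W'^{\dag}$ and subobjects of $W^{\dag}$ extend over the singular discs. They are then defined on all of the rigid analytic curve $C$, and are algebraic by GAGA.
\end{proof}

\subsection{Isocrystals of abelian schemes}

An abelian scheme $A$ over $\cU_k$ has an associated overconvergent $F$-isocrystal $\Hrig(A)$, which we take with coefficients in $\ol{\bQ}_p$.

\begin{proposition} \label{rigid}
The formation of $\Hrig(A)$ commutes with pullback, and takes isogenies to isomorphisms. The characteristic polynomial of Frobenius at a closed point $x$ is that of the abelian variety $A_x$. If $A$ is the special fiber of an abelian scheme $\cB$ over $\cU_{\ol{\bZ}_p}$, then the underlying isocrystal of $\Hrig(A)$ is $\HdR(\cB_{\ol{\bQ}_p})^{\dag}$.
\end{proposition}

\begin{proof}
See \cite[Th\'eor\`eme~5]{berthelot} and \cite{etesse}.
\end{proof}

\subsection{Companions}

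Let $\sigma \colon \ol{\bQ}_p \to \ol{\bQ}_{\ell}$ be a field isomorphism. A {\bf $\sigma$-companion} of $\cE$ is a lisse $\ol{\bQ}_{\ell}$-sheaf, or an overconvergent $F$-isocrystal when $\ell=p$, whose Frobenius polynomials are the images under $\sigma$ of those of $\cE$. When we speak of $\ell$-adic companions we mean that $\ell \ne p$.

\begin{theorem}[Abe \cite{abe}, Lafforgue \cite{lafforgue}] \label{abe}
Let $\cE$ be an irreducible overconvergent $F$-isocrystal on $\cU_k$ whose determinant has finite order. Then $\cE$ is pure of weight zero, its Frobenius polynomials have coefficients in a number field, and it has an irreducible $\sigma$-companion for every $\sigma$. Moreover, a pure overconvergent $F$-isocrystal is determined up to semisimplification by its Frobenius polynomials.
\end{theorem}

Every irreducible object has determinant of finite order after a constant twist, so the theorem applies to these as well. In particular, an irreducible Frobenius structure on $V$ is pure of weight one.

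\begin{theorem}[Drinfeld] \label{drinfeld}
Let $L$ be an irreducible rank two lisse $\ol{\bQ}_{\ell}$-sheaf on $\cU_k$ with determinant $\ol{\bQ}_{\ell}(-1)$, with infinite monodromy at some point of $\cD_k$, and with trace field $E$. There is an abelian scheme $A$ over $\cU_k$ of dimension $[E:\bQ]$, with $\End(A) \otimes \bQ=E$, whose Frobenius polynomial at each closed point is the norm from $E$ to $\bQ$ of that of $L$. The abelian scheme $A$ does not have potentially good reduction at the given point of $\cD_k$.
\end{theorem}

\begin{proof}
This combines \cite{D1} and \cite{D2}. For this formulation, see \cite[Theorem~2.2]{kyz} and \cite[\S 2]{lam}.
\end{proof}

\subsection{Passing to a cover}

\begin{lemma} \label{cover}
Let $V$ be as in Theorem~\ref{mainthm}. Its pullback to any connected finite \'etale cover of $U_{\ol{K}}$ is irreducible, and there is such a cover on which its local monodromy is unipotent. If condition (a) holds on a finite \'etale cover then it holds on $U$.
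\end{lemma}

\begin{proof}
The monodromy group of $V$ is an irreducible subgroup of $\SL_2$ containing a non-trivial unipotent element. It is therefore Zariski dense, and so are its subgroups of finite index. Being finitely generated, it has a subgroup of finite index in which no element has a root of unity other than~1 as an eigenvalue. This gives the required cover.

Finally, suppose that $\pi$ is a cover and that $\pi^*V$ is a summand of $\HdR(B)$. Then $V$ is a summand of $\pi_*\HdR(B)$, which is the Gauss--Manin connection of the Weil restriction of $B$.
\end{proof}

For all but finitely many $p$, a given cover has a good model that is finite \'etale and tame over $\cU_{\ol{\bZ}_p}$, and Frobenius structures pull back to it. The trace field can only shrink when we pull back or enlarge $k$.

\section{Abelian schemes in characteristic $p$} \label{s:charp}

\begin{proposition} \label{charp}
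Let $V$ be an irreducible unipotent connection of rank two with trivial determinant, whose residue is non-zero at $m \ge 1$ points. Let $\cE$ be a Frobenius structure on $V$ with trace field $E$, and assume that all points of $\cD_k$ are rational.
\begin{enumerate}
\item Every $\ell$-adic companion $L$ of $\cE$ is tame, has non-trivial unipotent monodromy at $m$ or more points, and has geometric monodromy group $\SL_2$.
\item The isocrystal $\cE$ is a subquotient of $\Hrig(A)$, for an abelian scheme $A$ of dimension $[E:\bQ]$ as in Theorem~\ref{drinfeld}.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{transfer}, the isocrystal $V^{\dag}$ is irreducible. Thus $\cE$ has companions, and $\rH^0(\cU_k,\cE)$ and $\rH^2_c(\cU_k,\cE)$ vanish. By the trace formula \cite{els}, the $L$-function of $\cE$ is the polynomial $\det(1-TF \mid \rH^1_c(\cU_k,\cE))$.

The local monodromy of $\cE$ is unipotent, so the $p$-adic Euler characteristic formula \cite[\S 4]{kedlaya2} shows that this polynomial has degree $2(2g-2+n)$. The $L$-function of $L$ has the same degree. The Grothendieck--Ogg--Shafarevich formula now shows that $L$ is tame.

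At a point of $\cD_k$, the isocrystal $\cE$ gives a two dimensional vector space with a Frobenius $\phi$ and a nilpotent operator $\nu$, the residue. These satisfy $\nu \phi=q \phi \nu$ and $\det \phi=q$. If $\nu \ne 0$ and $\phi$ acts on $\ker \nu$ by $\alpha$, then its other eigenvalue is $q\alpha$, and so $\alpha=\pm 1$. Since $\rH^0(\cU_k,\cE)=0$, the sum of the spaces $\ker \nu$ injects into $\rH^1_c(\cU_k,\cE)$, compatibly with Frobenius \cite[\S\S 9--10]{crew}. The $L$-function of $\cE$ therefore has at least $m$ zeros in $\{\pm 1\}$, counted with multiplicity, and so does that of $L$.

By \cite[1.8.4 and 3.2.3]{weil2}, the weight zero part of $\rH^1_c(\cU_{\ol{k}},L)$ comes from the inertia invariants at the points of $\cD_k$. A point contributes one dimension if the monodromy there is non-trivial and unipotent, and otherwise contributes nothing. There are thus at least $m$ such points. The geometric monodromy group is a reductive subgroup of $\SL_2$ containing a non-trivial unipotent element, and so it is $\SL_2$. This proves (a).

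Now apply Theorem~\ref{drinfeld} to $L$. The isocrystal $\Hrig(A)$ has the same Frobenius polynomials as the sum of the $p$-adic companions of $\cE$ attached to the embeddings $E \to \ol{\bQ}_p$. One of these companions is $\cE$, so (b) follows from Theorem~\ref{abe}.
\end{proof}

\begin{proposition} \label{degree}
Let $V$ be as in Theorem~\ref{mainthm}, and fix $d$ and $\delta>0$. Suppose that $p$ is sufficiently large, and that $\cE$ is a Frobenius structure on $V$ for which at least $\delta \cdot \#\cU(k)$ of the points $x \in \cU(k)$ have $[\bQ(a_x):\bQ] \le d$. Then the trace field of $\cE$ has degree at most $2^{2g+n+1} d/\delta$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{cover} and~\ref{transfer}, $\cE$ is irreducible. Let $e$ be the degree of its trace field $E$, and let $L_1, \ldots, L_e$ be the companions attached to the embeddings $E \to \ol{\bQ}_{\ell}$. They are pairwise non-isomorphic. Apply Proposition~\ref{charp} on the cover from Lemma~\ref{cover}, over an extension of $k$. We find that each $L_i$ is tame and has geometric monodromy group $\SL_2$.

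Call a pair $(i,j)$ \emph{dependent} if the geometric monodromy group of $L_i \oplus L_j$ is not $\SL_2 \times \SL_2$. In this case Goursat's lemma shows that the two representations into $\PGL_2$ are conjugate on the geometric fundamental group. The image of that group has trivial centralizer, so they are conjugate on $\pi_1(\cU_k)$. Thus $L_j \cong L_i \otimes \eta$, and comparing determinants gives $\eta^2=1$. For $p$ odd there are at most $2^{2g+n}$ such characters $\eta$. Hence there are at most $2^{2g+n}e$ dependent pairs.

Let $(i,j)$ be any other pair. After we fix an isomorphism of $\ol{\bQ}_{\ell}$ with the complex numbers, each $x \in \cU(k)$ gives a normalized Frobenius class $\theta_x$ in $\SU(2) \times \SU(2)$. Since the sheaves are tame, \cite{weil2} gives
\begin{displaymath}
\Big| \sum_{x \in \cU(k)} \tr \Lambda(\theta_x) \Big| \le (2g-2+n) \dim(\Lambda) \sqrt{q}
\end{displaymath}
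for every non-trivial irreducible representation $\Lambda$. The subset of $\SU(2) \times \SU(2)$ on which the two traces agree is closed and has measure zero. Its indicator function is therefore bounded above by a fixed finite linear combination of characters with integral less than $\delta/4d$. It follows that, once $p$ is large in terms of $g$, $n$, $d$, and $\delta$, the traces of $L_i$ and $L_j$ agree on a proportion at most $\delta/2d$ of $\cU(k)$.

On the other hand, if $a_x$ has degree at most $d$ then the traces of $L_1, \ldots, L_e$ at $x$ take at most $d$ values, and so they agree for at least $e^2/d$ pairs $(i,j)$. Averaging over $x$ gives
\begin{displaymath}
\frac{\delta e^2}{d} \le 2^{2g+n} e + \frac{\delta e^2}{2d},
\end{displaymath}
which is the stated bound.
\end{proof}

\section{Lifting to characteristic zero} \label{s:lift}

For a semistable abelian scheme $A$ over an open curve, we write $\omega_A$ for the Hodge bundle of its semi-abelian model. Its degree is bounded in \cite{kyz} when $p$ splits completely in $E$, and in \cite{lam}, with a bound depending on $p$, when $p$ is unramified in $E$. We need a bound that does not involve $p$, so we give a proof.

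\begin{proposition} \label{height}
Let $X$ be a smooth projective curve over $\ol{\bF}_p$ and let $Z \subset X$ be a finite set. Let $A$ be a semistable abelian scheme of dimension $e$ over $X \setminus Z$, with bad reduction at some point. Suppose that the ring of integers $\cO$ of a number field of degree $e$ acts on $A$. After replacing $A$ by an abelian scheme that is $p$-power isogenous to it, the Kodaira--Spencer map
\begin{displaymath}
\omega_A \to \omega_{A^{\vee}}^* \otimes \Omega^1_X(\log Z)
\end{displaymath}
is injective. In particular, $\deg \omega_A+\deg \omega_{A^{\vee}} \le e \deg \Omega^1_X(\log Z)$.
\end{proposition}

\begin{proof}
Let $F$ be the function field of $X$, and let $\hat{F}=\ol{\bF}_p(\!(t)\!)$ be its completion at a point of bad reduction. The character group $M$ of the toric part of the reduction is a non-zero torsion-free $\cO$-module, so it has $\bZ$-rank $e$. Thus $A$ has a Tate uniformization $T/Y$ over $\hat{F}$, where $T=\Hom(M,\bG_m)$, and where $M$ and $Y$ are invertible $\cO$-modules. Put $P=M \otimes_{\cO} Y$. The inclusion $Y \subset T(\hat{F})$ is given by a homomorphism $u \colon P \to \hat{F}^{\times}$.

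Taking valuations embeds $Y$ in $\Hom(M,\bZ)$ with finite index $c(A)$. Choose $A$ in its $\cO$-linear $p$-power isogeny class so that $c(A)$ is minimal.

Over $\hat{F}$, the Kodaira--Spencer map is the pairing of $M \otimes \hat{F}$ with $Y \otimes \hat{F}$ induced by the $\hat{F}$-linear map
\begin{displaymath}
\kappa \colon P \otimes \hat{F} \to \hat{F}\, dt, \qquad z \otimes 1 \mapsto \dlog u(z);
\end{displaymath}
see \cite[Ch.~III, \S 9]{fc}. Suppose that the pairing is degenerate. Then $\kappa$ kills a non-zero $(\cO \otimes \hat{F})$-submodule, and hence a minimal one. The ring $\cO \otimes \ol{\bF}_p$ is a product of rings of the form $\ol{\bF}_p[\epsilon]/(\epsilon^r)$, so this minimal submodule is extended from a minimal submodule $I$ of $P \otimes \ol{\bF}_p$.

Logarithmic differentials are fixed by the Cartier operator. The kernel of $\kappa$ on $P \otimes \ol{\bF}_p$ is therefore stable under $z \otimes \lambda \mapsto z \otimes \lambda^{1/p}$, and so it contains all Galois conjugates of $I$. The sum of these conjugates is $(p\fp^{-1}P/pP) \otimes \ol{\bF}_p$ for some prime $\fp$ of $\cO$ above $p$. Thus $u$ takes $p\fp^{-1}P$ to $p$th powers, and the formula $z \mapsto u(pz)^{1/p}$ extends $u$ to $\fp^{-1}P$.

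We obtain a lattice $Y'=\fp^{-1}Y$ in $T(\hat{F})$, and a subgroup $G=Y'/Y$ of $A(\hat{F})$. As $T$ has no geometric points of order $p$, the group $G$ consists of all geometric points of $A[\fp]$. These points are defined over $\hat{F}$, and hence are separable over $F$. Thus $G$ is an $\cO$-stable \'etale subgroup scheme of $A_F$. The quotient $A/G$ has uniformization $T/Y'$, and so $c(A/G)=c(A)/\#(\cO/\fp)$. This contradicts our choice of $A$.

The Kodaira--Spencer map is thus an injective map of vector bundles of the same rank, and the inequality follows on taking degrees.
\end{proof}

The use of a mapping space in the next proof follows \cite{st} and \cite{kyz}.

\begin{proposition} \label{lift}
Fix an integer $d$. After enlarging $K$ and $N$, there is a finite \'etale cover $\cU' \to \cU$ with the following property. Let $\iota$ be any embedding with $p \nmid N$, and let $A$ be an abelian scheme over $\cU_k$ as in Theorem~\ref{drinfeld}, of dimension at most $d$. Then there is an abelian scheme $\cB$ over $\cU'_{\ol{\bZ}_p}$, with constant $3$-torsion, whose special fiber is isogenous to the pullback of $A^8$.
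\end{proposition}

\begin{proof}
There are only finitely many continuous homomorphisms $\pi_1(U_{\ol{K}}) \to \GL_{2d}(\bF_3)$. Let $U'$ be the cover given by the intersection of their kernels. Enlarge $K$ and $N$ so that $K$ contains the cube roots of unity, $N$ is divisible by $\#\GL_{2d}(\bF_3)$, and $U'$ has a good model $\cU'=\cC' \setminus \cD'$ that is finite \'etale over $\cU$. By the specialization theorem for prime-to-$p$ fundamental groups \cite[XIII]{sga1}, every abelian scheme of dimension at most $d$ over $\cU_{\ol{\bF}_p}$ has constant 3-torsion over $\cU'_{\ol{\bF}_p}$. It is then semistable there, by Raynaud's criterion.

For $1 \le e \le d$, let $\cA_e$ be the moduli scheme over $S$ of principally polarized abelian varieties of dimension $8e$ with level~3 structure. Let $\cA_e^*$ be its minimal compactification. This is projective over $S$, and the Hodge line bundle is ample on it \cite[Ch.~V, \S 2]{fc}. Maps from fibers of $\cC'$ to $\cA_e^*$ of Hodge degree at most $4e \deg \Omega^1_{C'}(\log D')$ are therefore parametrized by a scheme of finite type over $S$.

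By Chevalley's theorem, the maps that carry $\cU'$ into $\cA_e$ form a constructible subset of this scheme. After enlarging $N$, generic smoothness and noetherian induction allow us to write this subset as a finite union of locally closed subschemes that are smooth over $S$. Let $\cM$ be the disjoint union of these subschemes, over all $e \le d$. There is a universal abelian scheme over $\cU' \times_S \cM$.

Now let $A$ be given, of dimension $e$. After an isogeny, we may assume that $\cO_E$ acts on it. Pull it back to $\cU'_{\ol{\bF}_p}$ and apply Proposition~\ref{height}; this does not change the 3-torsion. By Zarhin's trick, $(A \times A^{\vee})^4$ has a principal polarization, and its Hodge degree is at most $4e \deg \Omega^1_{C'}(\log D')$. It thus defines an $\ol{\bF}_p$-point of $\cM$. Since $\cM$ is smooth over $S$, this point lifts to a $\ol{\bZ}_p$-point over $\iota$, which gives $\cB$.
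\end{proof}

\section{Proof of Theorem~\ref{mainthm}} \label{s:proof}

We first check that the conditions are necessary. This argument is standard.

\begin{lemma} \label{necessary}
Condition (a) implies condition (b).
\end{lemma}

\begin{proof}
For all but finitely many $p$, the abelian scheme $A$ extends over $\cU_{\ol{\bZ}_p}$. Let $H$ be the $F$-isocrystal of its special fiber. Then $V^{\dag}$ is a summand of the isocrystal underlying $H$, and it is irreducible by Lemmas~\ref{cover} and~\ref{transfer}. Frobenius pullback permutes the finitely many irreducible constituents of that isocrystal, so after enlarging $k$ it fixes $V^{\dag}$. Choosing an eigenvector of Frobenius on $\Hom(V^{\dag},H)$, we obtain a sub-$F$-isocrystal $\cE_0 \subset H$ with underlying isocrystal $V^{\dag}$.

The Frobenius polynomials of $H$ are rational, so by Theorem~\ref{abe} every $p$-adic companion of $\cE_0$ is a constituent of $H$. There are thus at most $\dim A$ of them, and the Frobenius polynomials of $\cE_0$ generate a field of degree at most $\dim A$. The determinant of $\cE_0$ is constant. Normalizing it requires at most one square root, so (b) holds with $d=2 \dim A$.
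\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
It is clear that (b) implies (c), so by Lemma~\ref{necessary} it remains to show that (c) implies (a). By Proposition~\ref{degree}, after increasing $d$ there are infinitely many $p$ at which $V$ has a Frobenius structure with trace field of degree at most $d$. This property persists when we enlarge $K$, $N$, or $k$, and when we pass to a finite \'etale cover. By Lemma~\ref{cover}, we may thus assume that $V$ is a unipotent connection. Enlarge $K$ and $N$ as in Proposition~\ref{lift}, and let $\pi \colon U' \to U$ be the resulting cover.

Choose one of our primes $p$ that does not divide $N$, and let $\cE$ be the Frobenius structure there. By Proposition~\ref{charp}, $\cE$ is a subquotient of $\Hrig(A)$ for an abelian scheme $A$ of dimension at most $d$. Let $\cB$ be the lift provided by Proposition~\ref{lift}, and let $B$ be its generic fiber. By Proposition~\ref{rigid}, $(\pi^*V)^{\dag}$ is a subquotient of $\HdR(B)^{\dag}$.

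The connection $\HdR(B)$ is unipotent, since $B$ has constant 3-torsion. Lemma~\ref{transfer} thus shows that $\pi^*V$ is a subquotient of $\HdR(B)$ as an algebraic connection over $\ol{\bQ}_p$. By Deligne's semisimplicity theorem \cite{hodge2}, it is a direct summand.

The abelian scheme $B$, the inclusion of $\pi^*V$, and the projection onto it are all defined over a finitely generated $\ol{K}$-algebra. Specializing at a $\ol{K}$-point shows that (a) holds on $U'$. It therefore holds on $U$, by Lemma~\ref{cover}.
\end{proof}

\begin{remark}
In the unipotent case, the primes excluded in this proof depend only on $\cU$ and on the bound for the degree of the trace field. Apart from the last step, we also used only that $V$ is defined over $\ol{\bQ}_p$.
\end{remark}

\section{Proof of Theorem~\ref{oneprime}} \label{s:one}

Let $V$ be of uniformizing type, and put $\chi=2g-2+n$. Then $\deg \cL=\chi/2>0$, and every residue of $V$ is non-zero. A horizontal line subbundle of $V$ would have degree zero, and so would map to zero in $V/\cL$; it would then equal $\cL$, which is not horizontal. Thus $V$ is irreducible. The same argument shows that $\cL$ is the only line subbundle of positive degree.

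We enlarge $k$ whenever convenient. Since $p$ is unramified in $K$, we may regard $(\cC,\cD)$ as a curve over the Witt ring $W=W(k)$.

Proposition~\ref{charp} gives an elliptic curve $A$ over $\cU_k$ with $\Hrig(A) \cong \cE$. As all $n$ residues are non-zero, $A$ has multiplicative reduction at every point of $\cD_k$. Let $f \colon \cC_k \to \ol{\cM}_{1,1}$ be the classifying map, and put $\omega=\omega_A$. By Proposition~\ref{height}, we may assume that the Kodaira--Spencer map $\omega^{2} \to \Omega^1_{\cC_k}(\log \cD_k)$ is non-zero. Thus $0<\deg \omega \le \chi/2$.

The canonical extension of the universal de Rham bundle defines a logarithmic crystal on the special fiber of $\ol{\cM}_{1,1}$. Let $\cH$ be its pullback under $f$; this is the logarithmic Dieudonn\'e crystal of $A$ (see \cite[\S 4]{kt}). For any lift $(\cC',\cD')$ of $(\cC_k,\cD_k)$ to $W$, it gives a vector bundle $\cH_{\cC'}$ with a logarithmic connection having nilpotent residues. The reduction of this bundle is an extension of $\omega^{-1}$ by $\omega$, and the associated overconvergent isocrystal is $\Hrig(A)$. In particular, Lemma~\ref{transfer} identifies $V$ with $\cH_{\cC} \otimes \ol{\bQ}_p$.

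\begin{lemma} \label{hodgeline}
The subbundle $\omega$ lifts to a subbundle of $\cH_{\cC}$, and the Kodaira--Spencer map of $A$ is an isomorphism.
\end{lemma}

\begin{proof}
By its uniqueness, $\cL$ descends to a subbundle of $\cH_{\cC}[1/p]$. Its saturation in $\cH_{\cC}$ is a reflexive sheaf of rank one on a regular surface, and hence a line bundle. The reduction of this line bundle has degree $\chi/2$ and injects into the reduction of $\cH_{\cC}$. It maps to zero in $\omega^{-1}$, so it is contained in $\omega$. Since $\deg \omega \le \chi/2$, it is equal to $\omega$. Both statements follow.
\end{proof}

The next argument is due to Mochizuki \cite[Ch.~I]{mochizuki}.

\begin{lemma} \label{unique}
Up to isomorphism, $(\cC,\cD)$ is the only lift $(\cC',\cD')$ for which $\omega$ lifts to a subbundle of $\cH_{\cC'}$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the logarithmic tangent bundle of $\cC_k$. The Kodaira--Spencer map identifies $\Theta$ with $\omega^{-2}$, which has no non-zero sections. Suppose that the two pointed curves have been identified modulo $p^m$, where $m \ge 1$. The two lifts of $\omega$ then agree modulo $p^m$, since $\rH^0(\omega^{-2})=0$.

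Modulo $p^{m+1}$, the curves differ by a class $\xi \in \rH^1(\Theta)$. The two values of the crystal are compared locally by the Taylor series of the connection, and since $p$ is odd only its first order term contributes. The obstructions to lifting the subbundle on the two curves therefore differ by the image of $\xi$ in $\rH^1(\omega^{-2})$. Both obstructions vanish, so $\xi=0$, and the identification extends modulo $p^{m+1}$. The lemma follows by induction and formal GAGA.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{oneprime}]
By Lemma~\ref{hodgeline}, the map $f$ is logarithmically \'etale. That is, it is a finite \'etale cover of $\cM_{1,1}$ that is tamely ramified at the cusp. It therefore lifts to such a cover $f' \colon \cC' \to \ol{\cM}_{1,1}$ over $W$. Let $A'$ be the corresponding family of elliptic curves.

The bundle $\cH_{\cC'}$ is the logarithmic de Rham bundle of $A'$, and its Hodge filtration lifts $\omega$. Lemma~\ref{unique} thus identifies $(\cC',\cD')$ with $(\cC,\cD)$, and so $V \cong \HdR(A')$ over $\ol{\bQ}_p$. Spreading out and specializing as in \S \ref{s:proof}, we obtain a family over $U_{\ol{K}}$ with the same properties.
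\end{proof}

\end{document}
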